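\documentclass[12pt]{amsart}
\usepackage[letterpaper,centering,text={6in,9in}]{geometry}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\Hess}{Hess}

\title[Lagrangian sections and theta functions]{Floer cohomology of Lagrangian sections over a singular affine surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Floer triangle product on the linear sections of a Lagrangian torus fibration over a compact integral affine surface with focus-focus singularities. For suitable almost complex structures that make the fibers small, the intersection points of these sections multiply as the theta functions of Gross--Hacking--Siebert, to any prescribed order in the symplectic area. Pascaleff obtained such a formula when the monodromy-invariant directions of the singularities are parallel. We place no condition on these directions, so the result covers the mirrors of the projective plane with a nodal or a smooth cubic, as well as K3 surfaces. The wall-crossing automorphisms are recovered from the associativity of the triangle product, and no tropical gluing theorem is needed.
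\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Strominger--Yau--Zaslow picture attaches two spaces to a singular integral affine surface $B$. One is a symplectic four-manifold $X(B)$, fibered over $B$ in Lagrangian tori and carrying Lagrangian sections $L(d)$, $d\in\Z$. The other is a projective surface whose homogeneous coordinate ring has a basis of theta functions. The set $B(\frac1n\Z)$ of $\frac1n$-integral points indexes both the intersections $L(d)\cap L(d+n)$ and the theta functions of degree $n$. A proposal of Abouzaid, Gross and Siebert predicts that the two bases have the same multiplication table \cite[Ch.~8]{clay}, \cite{gs-theta}.

Pascaleff \cite{pascaleff} proved this for the affine manifold of $\C\mathbb P^2$ with a conic and a line. He also extended the computation to bases in which all monodromy-invariant directions are parallel. In that situation $X(B)$ has a Lefschetz fibration adapted to the sections, and the walls issuing from the singular points never cross. In this article the directions are arbitrary. The walls then scatter, in general infinitely often.

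\subsection{Summary of results}

Let $B$ be a compact oriented integral affine surface with focus-focus singularities, either closed or with convex polygonal boundary. The symplectic form on $X(B)$ is given by a multivalued convex potential $K$ on $B$. It need be neither exact nor rational. Section~\ref{sec:symplectic} contains the precise definitions.

We weight a triangle of area $a$ by $T^a$ and work over the Novikov ring of series $\sum c_iT^{a_i}$ with $c_i\in\R$ and $0\le a_i\to\infty$. Let $A_n$ be the free module with basis $\{\vartheta_p\mid p\in B(\frac1n\Z)\}$. Counting pairs of jagged paths in the scattering diagram of $B$ defines a product $A_m\otimes A_n\to A_{n+m}$ (Section~\ref{sec:tropical-defs}). Let
\[
\psi_{d,n}:HF^0(L(d),L(d+n))\to A_n
\]
be the isomorphism sending the intersection point over $p$ to $\vartheta_p$.

The almost complex structures we use are called \emph{$(\tau,\epsilon)$-collapsed} (Definition~\ref{def:collapsed}). Here $\epsilon$ is the size of the torus fibers relative to the base, and $\tau$ measures a small rotation. Near the singular fibers they are only required to be tame.

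\begin{theorem}\label{thm:main}
Fix $d\in\Z$, $n,m\ge1$ and $E>0$. There is a $\tau_0>0$, and for each $0<\tau<\tau_0$ an $\epsilon_0>0$, with the following property. For $0<\epsilon<\epsilon_0$ and every regular choice of $(\tau,\epsilon)$-collapsed almost complex structures, the Floer triangle product satisfies
\[
\psi_{d,n+m}(\mu^2(q,p))\equiv\vartheta_q\vartheta_p \pmod{T^E}
\]
for all $p\in L(d)\cap L(d+n)$ and $q\in L(d+n)\cap L(d+n+m)$. If $K$ is single-valued and $E$ is large, the congruence is an equality.
\end{theorem}

This establishes the proposal for triangle products over surfaces. Some restriction on the almost complex structure is to be expected: all generators have degree zero, so a continuation map may change the basis by a triangular substitution. We do not know whether one can take $\tau=0$. The rotation is a two-dimensional device, and we prove nothing for bases of higher dimension.

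The theorem follows from a finer correspondence, in which one section is replaced by a torus fiber $F_b$.

\begin{theorem}\label{thm:fiber}
For general $b\in B$, and in the same limit, the count of triangles on $L(d)$, $L(d+n)$, $F_b$ with a corner over $p$ equals the weighted count of jagged paths from $p$ to $b$. This holds separately for each area and each homotopy class of the side on $F_b$.
\end{theorem}

When $B$ is a sphere, $X(B)$ is diffeomorphic to a K3 surface. If one then asks only for the ring and not for the basis, the limit can be removed.

\begin{theorem}\label{thm:k3}
Let $B$ be a sphere. For any regular choice of tame almost complex structures there are isomorphisms $HF^0(L(d),L(d+n))\cong A_n$ over the complex Novikov field, for all $d\in\Z$ and $n\ge1$, that intertwine the products exactly.
\end{theorem}

The proof has three parts. In Section~\ref{sec:collapse} we use Stokes' theorem and monotonicity to locate the disks that can be attached to a triangle. The rotation moves these disks slightly to the left of the tropical walls, and so off the intersection points of the sections. In Section~\ref{sec:wall-crossing} we multiply by generators of very high degree to show that the triangle counts for nearby fibers differ by an automorphism. In Section~\ref{sec:tropical} we identify these automorphisms by induction on area.

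\subsection{Context and related work}

\subsubsection{Distinguished bases}
The basis of intersection points has been identified for elliptic curves \cite{pz}, abelian varieties \cite{fukaya-abelian} and toric varieties \cite{abouzaid06}, where the fibration is smooth. Besides \cite{pascaleff}, computations with singular fibers include those of Chan--Pomerleano--Ueda \cite{cpu}, Groman \cite{groman-wrapped} and Abouzaid--Sylvan \cite{as}. These concern conic bundles and related local models, and they use a torus symmetry. Theta functions were constructed by Gross, Hacking and Siebert \cite{gs-theta,ghs}. We follow them in reading off structure constants as constant terms.

\subsubsection{Torus fibrations and holomorphic disks}
The collapsing limit is due to Kontsevich--Soibelman \cite{ks01} and Fukaya \cite{fukaya-morse}, and the scattering diagram to Kontsevich--Soibelman \cite{ks06} and Gross--Siebert \cite{gs11}. Its relation to holomorphic disks on the fibers was established by Auroux \cite{auroux} for one singular point, by Lin \cite{lin} for elliptic K3 surfaces, and by Bardwell-Evans--Cheung--Hong--Lin \cite{bchl} for log Calabi--Yau surfaces. Venugopalan and Woodward \cite{vw} give a tropical formula for disk potentials of almost toric manifolds. Our pairing of sections with fibers comes from family Floer theory \cite{abouzaid-icm}, and our rotation imitates the change of hyperk\"ahler phase in Lin's work.

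\subsubsection{Homological mirror symmetry}
Hacking and Keating proved homological mirror symmetry for log Calabi--Yau surfaces \cite{hk22}; see also \cite{varolgunes,pascaleff26}. They have also treated projective K3 surfaces, up to an unspecified change of the Novikov variable \cite{hk25}. Groman \cite{groman26} reconstructs mirrors of four-manifolds from relative symplectic cohomology. These theorems identify categories or spaces. To our knowledge they do not identify the individual intersection points of the sections, which is the content of Theorem~\ref{thm:main}. Theorem~\ref{thm:k3} concerns only the sections $L(d)$, but it allows irrational symplectic forms and involves no change of variable.

\section{Symplectic constructions}\label{sec:symplectic}

\subsection{The affine base}

Let $B$ be a compact connected oriented surface and $\Delta$ a finite set of interior points. We assume that $B_0=B\setminus\Delta$ has an atlas with transition maps in $SL(2,\Z)\ltimes\Z^2$, and we write $\Lambda\subset TB_0$ for the integral vectors.

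Each $s\in\Delta$ is modeled on a point $(0,\sigma)\in\R^2$ with $\sigma$ irrational. The line $x_1=0$ is the \emph{invariant line}, and it separates the left side $x_1<0$ from the right side. Affine coordinates are $(x_1,x_2)$ across the half-line above $s$, and $(x_1,x_2-\max(x_1,0))$ across the half-line below $s$. The irrationality of $\sigma$ can always be arranged by sliding $s$ along this line.

The boundary, if present, is locally convex and polygonal, with sides of rational slope. Near the $j$th side, $B$ is given by $h_j\le0$, where $h_j$ is affine with primitive integral differential. Letting the $h_j$ take small positive values gives an open surface $B^+\supset B$.

We assume that $\partial B$ contains no rational points. A base that does have rational boundary points is first enlarged by moving its sides outward by a small generic distance. This leaves $B(\frac1n\Z)$ unchanged for $n$ in any given finite range. It plays the role of the positive perturbation in \cite{pascaleff}.

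\subsection{Potentials and nodal fibers}

Consider the Tate family $\C^*/c^{\Z}$ over a small disk with coordinate $c=c_1+ic_2$. For the imaginary part of its holomorphic symplectic form, it is a Lagrangian fibration with a Lagrangian section and one nodal fiber. Put $\ell=-\frac1{2\pi}\log|c|$ and $t=\frac1{2\pi}\arg c$. The action coordinates, normalized to vanish at $c=0$, satisfy
\[
\dd I_1=\ell\,\dd c_1+t\,\dd c_2,\qquad \dd I_2=\dd c_2 .
\]
The smooth function $H=\frac12|c|^2+\sigma c_2$ has $\dd H=x_1\dd I_1+x_2\dd I_2$, where
\[
x_1=c_1/\ell,\qquad x_2=\sigma+c_2-tx_1 .
\]
Its Hessian in the coordinates $I$ is $|\dd c|^2-x_1\Hess_cI_1=|\dd c|^2+O(1/\ell)$, which is positive for small $c\neq0$. Thus $c\mapsto x$ is a local diffeomorphism away from $0$. It preserves the sign of the first coordinate and is a translation on the line $c_1=0$, so it is a homeomorphism near $0$ on each half-disk. Since $t$ increases by one around the origin, this identifies the disk with the model at $s$.

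The Legendre transform $K_s=x_1I_1+x_2I_2-H$ is single-valued. Both $K_s$ and $\dd K_s=\sum I_i\,\dd x_i$ tend to zero at $s$. The Hessian of $K_s$ in the coordinates $x$ is the metric just computed. It dominates a multiple of the Euclidean metric on each half-disk, because $|\dd x|\le C|\dd c|$.

\begin{definition}
A \emph{potential} $K$ on $B$ is a system of local functions whose differences are affine. We require that it be smooth with positive definite Hessian $g$ on $B_0$, and that near each $s\in\Delta$ it have a branch equal to a positive multiple of $K_s$.
\end{definition}

We extend $K$ to $B^+$, and near $s$ we always use the branch just mentioned. Potentials exist for the polarized bases of the Gross--Siebert program.

\begin{proposition}\label{prop:potential}
Suppose $B$ is divided into convex polygons so that each singular point is interior to an edge along its invariant line, and no edge contains two. Let $\varphi$ be a multivalued function that is affine on the polygons, has a positive kink along each interior edge, and has a branch $k|x_1|$ near each singular point. Then there is a potential $K$ with $K-\varphi$ single-valued.
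\end{proposition}

\begin{proof}
Enlarge $B$ slightly and prolong the edges. On each edge choose a function with positive second derivative that vanishes at the ends and has its minimum at the singular point, if there is one. On a polygon, subtract a small multiple of $|x|^2$ from these boundary values. Extend the result as the supremum of the affine functions below it with slope at most a large constant, and add the multiple back. This gives a Lipschitz function $\varphi'$ that is uniformly convex on each polygon.

For small $\delta$ the kinks of $\varphi$ dominate those of $\delta\varphi'$. So $\varphi+\delta\varphi'$ is locally uniformly convex on $B_0$, and it has a strict local minimum at each $s$. Smooth it on $B_0$ by local convolutions and regularized maxima, with a small uniform error. Finally, near $s$, take the regularized maximum with $\delta'K_s+C$, where $\delta'$ is small and $C$ slightly exceeds the minimum value.
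\end{proof}

\subsection{The Lagrangian sections}\label{sec:sections}

Let $\theta_1,\theta_2$ be the fiber coordinates on $TB_0/\Lambda$. For a local function $\psi$ on the base put
\[
\lambda_\psi=\sum_i\partial_i\psi\,\dd\theta_i,\qquad
\omega_\psi=\dd\lambda_\psi=\sum_{i,j}\partial_i\partial_j\psi\,\dd x_i\wedge\dd\theta_j .
\]
The form $\omega=\omega_K$ is symplectic. Gluing in the Tate families, with rescaled forms, gives $\pi:X(B)\to B$, which extends over $B^+$.

Define $L(d)=\{\theta=-dx\}$. Near a nodal fiber this is the image of the zero section under the flow of a multiple of $H$, so it extends to a smooth Lagrangian section. The sections are disjoint over $s$ because $\sigma$ is irrational. Hence $L(d)$ and $L(d+n)$ meet transversely, once over each point of $B(\frac1n\Z)$. We denote an intersection point by its projection, and call $n$ its \emph{degree}.

Let $U$ be a disk around $s$. The group $H_1(\pi^{-1}(U\setminus s))$ is generated by a loop in $L(0)$ and by the $\theta_1$-circle, and the latter freely generates $H_1(\pi^{-1}(U))$. Also $\omega$ is exact over $U$, and $\dd\theta_1$ and $\lambda_K$ vanish on $L(0)$. Therefore, after a modification over an arbitrarily small neighborhood of $s$, the form $\dd\theta_1$ extends as a closed form and $\lambda_K$ extends as a primitive of $\omega$. Since $L(d)$ is a Lagrangian disk over $U$, integrals along paths in $L(d)$ with ends outside that neighborhood are still computed by the primitives $-dx_1$ and $-dK$.

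\subsection{Almost complex structures}

Choose a smooth $\chi:B^+\to[0,1]$ that is positive exactly on the interior of $B$. Let $\mathsf j$ be the counterclockwise rotation by a right angle for $g$, and put $R=1+\tau\chi\mathsf j$, where $0\le\tau\le1$. Over the regular locus, write tangent vectors as pairs (horizontal, vertical) and set
\[
J_{\tau,\epsilon}(\epsilon R\xi,\xi')=(-\epsilon R\xi',\xi),\qquad g_\epsilon=\epsilon^{-2}g\oplus g .
\]
For a bilinear form $M$ on the base let $\Omega_M=\sum M_{ij}\,\dd x_i\wedge\dd\theta_j$. For $Y=(\epsilon R\xi,\xi')$ we have
\begin{equation}\label{eq:lines}
\Omega_M(Y,J_{\tau,\epsilon}Y)=\epsilon\bigl(M(R\xi,\xi)+M(R\xi',\xi')\bigr).
\end{equation}
Taking $M=g$ gives $\epsilon(|\xi|^2+|\xi'|^2)$, so $\omega$ tames $J_{\tau,\epsilon}$.

\begin{definition}\label{def:collapsed}
A tame almost complex structure $J$ is \emph{$(\tau,\epsilon)$-collapsed} if it equals $J_{\tau,\epsilon}$ over $B^+\setminus B$, and $|J-J_{\tau,\epsilon}|_{g_\epsilon}<\epsilon$ over all points at distance at least $\epsilon$ from $\Delta$.
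\end{definition}

By a \emph{curve} we mean a map that is holomorphic for a domain-dependent family of such structures. Over a compact subset of $B_0$ and for small $\epsilon$, equation \eqref{eq:lines} shows that along a curve
\begin{equation}\label{eq:compare}
|\Omega_M|\le C|M|\,\omega,\qquad C^{-1}\epsilon\,\dd\mathrm{Area}_{g_\epsilon}\le\omega\le C\epsilon\,\dd\mathrm{Area}_{g_\epsilon},
\end{equation}
with $C$ independent of $\tau$ and $\epsilon$.

Polygons with corners over $B$ stay over $B$. Indeed, outside $B$ the local function $h_j+i\epsilon\,\dd h_j(\theta)$ is holomorphic, and it maps $L(d)$ to a line that is not vertical. By the open mapping theorem and Schwarz reflection, $h_j$ is locally constant on a curve near any positive local maximum. If $\max_jh_j$ had a positive maximum, the set where it is attained would thus be open and closed, which is impossible.

\subsection{Floer cohomology, gradings and signs}\label{sec:floer}

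We use the sections $L(d)$, in increasing order, followed by at most one smooth fiber $F_b$ over an interior point. The orientation of the fibers trivializes the canonical bundle, and all these Lagrangians have Maslov class zero.

In this situation Floer theory in dimension four is defined by classical transversality \cite[\S8c]{seidel-quartic}, \cite[\S2]{ss}. For each Lagrangian $L$, a generic $J_L$ admits no nonconstant spheres and no nonconstant disks on $L$. One counts polygons for generic domain-dependent structures that equal $J_L$ along the side on $L$. We call such a choice \emph{regular}. There are then finitely many rigid triangles of bounded area, and the $A_\infty$ relations hold in each homotopy class. Regularity is achieved by arbitrarily small perturbations, so a regular collapsed choice for three sections extends to one for all our Lagrangians.

The tangent planes of the sections and fibers are identified with $TB$. Thus a spin structure on $B$ gives spin structures on all of them, translation-invariant on the fibers. In the coordinates $x+i\epsilon\theta$ these planes are $(1-i\epsilon d)\R^2$ and $-i\R^2$. At each intersection point, the second plane is obtained from the first by a clockwise scalar rotation through less than $\pi$. As in \cite[\S\S3.3, 4.6]{pascaleff}, every generator therefore has Maslov index zero and a canonically trivial orientation line. The differentials vanish, and $\mu^2$ is associative.

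Three such affine planes in $\C^2$ are products of lines. They bound exactly one holomorphic triangle, whose components are Riemann maps or constants. Its linearized operator is an invertible rank one operator tensored with $\R^2$, so all these triangles are regular and have the same sign. Reversing all generators if necessary, we take this sign to be $+1$.

\section{A collapse of holomorphic triangles}\label{sec:collapse}

\subsection{Classes of triangles}

A \emph{class} at $x\in B_0$ is a triple $\alpha=(n,v,a)$. It consists of a \emph{degree} $n\in\Z$, a \emph{momentum} $v\in T_xB$ with $v\equiv nx$ modulo $\Lambda$, and an \emph{energy} $a\in\R$. Classes form a local system of groups, with parallel transport $\dd v=n\,\dd x$, $\dd a=g(v,\dd x)$. In a chart,
\begin{equation}\label{eq:class}
v=nx-l,\qquad a=e-nK(x)+\dd K_x(v),
\end{equation}
for constants $l\in\Z^2$ and $e\in\R$. We identify a class with its transports to nearby points. For $p\in B(\frac1n\Z)$, let $[p]$ be the class equal to $(n,0,0)$ at $p$.

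To move a class \emph{backward} is to transport it along the straight line in the direction $-v$. This lowers its energy. If $n>0$, the motion stops at a point of $B(\frac1n\Z)$, where $v=0$. A backward move of Euclidean length $t$ lowers the energy by at least $cnt^2$. Here $c>0$ is fixed for each compact chart and for each half-disk at a singular point.

Let $\cO_x$ be the category with objects $\Z$ whose morphisms $d\to d'$ are series $\sum c_\alpha z^\alpha$ in classes of degree $d'-d$, with finitely many terms below each energy. Composition is multiplication, and $T^a=z^{(0,0,a)}$. For a series $f$ of degree $n$ and $r\in B(\frac1n\Z)$, write the part of $f$ whose momentum vanishes at $r$ as $\langle f\rangle_r\,z^{[r]}$.

Consider a triangle with sides on $L(d)$, $L(d+n)$, $F_b$. Its corner $p$ on the two sections is its \emph{input}. Its class at $b$ is $(n,v,a)$, where $v=\int\dd\theta$ along the side on $F_b$ and $a$ is the area. Let $\rho_b(p)\in\cO_b(d,d+n)$ be the signed sum of $z^\alpha$ over all triangles with input $p$. The $A_\infty$ relation gives
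\begin{equation}\label{eq:functor}
\rho_b(\mu^2(q,p))=\rho_b(q)\rho_b(p).
\end{equation}

\subsection{Area estimates}

A \emph{test function} is a smooth function on $B_0$ that is an affine function of $x_1$ near each singular point.

Fix $\tau$. A \emph{cap} at $y\in B_0$ is a sequence of curves of bounded area, with $\epsilon\to0$, of the following kind. Each domain is a disk. Its boundary is either a loop $Z$, or an arc $Z$ together with an arc mapped to a fixed $L(d)$. The images of $Z$ have bounded $g_\epsilon$-length, and their projections converge to $y$. After passing to a subsequence, $\int_Z\dd\theta$ tends to some $\gamma\in\Lambda_y$ and the area tends to some $a$. The class of the cap is $(0,\gamma,a)$.

\begin{lemma}\label{lem:stokes}
For a test function $\psi$, the integral of $\omega_\psi$ is
\begin{align*}
&n\psi(p)-n\psi(b)+\dd\psi_b(v)&&\text{on a triangle counted by }\rho_b(p),\\
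&n\psi(p)+m\psi(q)-(n+m)\psi(r)&&\text{on a triangle counted by }\mu^2(q,p)\text{ with output }r,\\
&\dd\psi_y(\gamma)&&\text{in the limit on a cap.}
\end{align*}
The same holds if $\psi$ is single-valued and equals $K$ near $\Delta$. It holds modulo $\Z$ if $\psi$ is multivalued, vanishes near $\Delta$, and has branches differing by integral affine functions.
\end{lemma}

\begin{proof}
On $L(d)$ the form $\lambda_\psi$ has primitive $-d\psi$. Apply Stokes' theorem, using the extensions of Section~\ref{sec:sections}. In the multivalued case the forms $\lambda_\psi$ differ by differentials of circle-valued functions. They define a connection on a circle bundle with curvature $\omega_\psi$, and the functions $-d\psi$ define a flat section along $L(d)$. The formulas compute its holonomy.
\end{proof}

\begin{lemma}\label{lem:finite}
Over a compact subset of a chart, the classes of caps and triangles satisfy $|v|\le C(a+n)$. Those of energy at most $E$, with a given input in the case of triangles, lie in a finite set independent of $\tau$ and of small $\epsilon$. The same holds for the areas at most $E$ that occur in $\mu^2(q,p)$. Near a singular point, sums of cap classes of total energy at most $E$ have only finitely many values of $e$.
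\end{lemma}

\begin{proof}
For the inequality, apply Lemma~\ref{lem:stokes} and \eqref{eq:compare} to the coordinate functions multiplied by a cutoff.

On a finite cover, the differences of the branches of $K$ form a cocycle of affine functions. It is a real linear combination of cocycles of integral affine functions. A partition of unity therefore gives $K=K^0+\sum t_i\psi^i$, where $K^0$ is single-valued and the $\psi^i$ are multivalued as in Lemma~\ref{lem:stokes}. By that lemma, a triangle has $e=nK(p)+\sum t_ik_i$ for integers $k_i$, and these are bounded by \eqref{eq:compare}. Caps and triangles on three sections are treated in the same way. Near $\Delta$ the $\psi^i$ vanish, so a cap there has $e=\sum t_ik_i$ with $|k_i|\le Ca$.
\end{proof}

We now fix an arbitrary regular collapsed choice for every $(\tau,\epsilon)$ with $\tau>0$. By Lemma~\ref{lem:finite}, for fixed $\tau$ we may regard $\mu^2$ and $\rho_b$ as having coefficients in the ring $\Bbbk_0$ of germs at $\epsilon=0$ of arbitrary real functions. Letting $\tau$ vary gives coefficients in the ring $\Bbbk$ of germs at $\tau=0$ of $\Bbbk_0$-valued functions. Since the choices were arbitrary, Theorems~\ref{thm:main} and~\ref{thm:fiber} say that these coefficients are certain constants in $\R\subset\Bbbk$.

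\begin{lemma}\label{lem:monotone}
For each compact annulus in $B_0$ there is a $c>0$ with the following property. Given $d,d'$, for small $\epsilon$, every connected curve that crosses the annulus, and whose boundary over the annulus lies on $L(d)\cup L(d')$, has area at least $c$ over it.
\end{lemma}

\begin{proof}
Put $n=|d'-d|$. If $n\ne0$, remove the disks of radius $c_1/n$ around the points of $B(\frac1n\Z)$, where $c_1$ is small and independent of $n$. Over what remains, the two sections are a definite distance apart. There the geometry of $(g_\epsilon,\omega/\epsilon)$ and of the sections is uniformly bounded as $\epsilon\to0$. The monotonicity lemma \cite{sikorav} gives a definite $g_\epsilon$-area in each ball of a fixed small radius centered on the curve. Its proof uses only the isoperimetric inequality and \eqref{eq:compare}, so it applies to domain-dependent structures.

The removed disks can be collapsed to points by a uniformly Lipschitz map close to the identity. A path crossing the annulus therefore contains the centers of at least $c_2/\epsilon$ disjoint balls of this kind. Now use \eqref{eq:compare}.
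\end{proof}

\subsection{The location of the walls}

Call a cap \emph{essential} if its curves meet a nodal fiber. Let $W^\tau$ be the closure, in the local system of classes, of the set of classes of essential caps. Let $W$ be the set of limits of elements of $W^\tau$ as $\tau\to0$.

\begin{proposition}\label{prop:left}
If $(0,\gamma,a)\in W^\tau$ at $y$, then $a\ge c$ and, in any integral affine chart,
\[
\det(\gamma,y)\in\Z+[c\tau,\,C\tau a].
\]
The positive constants $c$ and $C$ are independent of $\tau$ and locally uniform in $y$.
\end{proposition}

\begin{proof}
An essential cap crosses a fixed small annulus around some singular point. By Lemma~\ref{lem:monotone} it has a definite area there.

Inside these annuli replace $x$ by $\hat x=s+\kappa\cdot(x-s)$, and put $\hat x=x$ elsewhere. Here $\kappa$ is a logarithmic cutoff that vanishes near $s$ and satisfies $|x-s|\,|\dd\kappa|\le\delta$. Let $\theta'=\theta+dx$, which vanishes on $L(d)$. The local one-forms $\det(\dd\theta',\hat x)$ differ by differentials of circle-valued functions that vanish on $L(d)$. Near $s$ they equal $\sigma\,\dd\theta_1'$, which extends as a closed form. They therefore define a connection with a flat section along $L(d)$. Its curvature $\eta$ vanishes near the nodal fibers, and on the cap $\int\eta$ tends to $\det(\gamma,y)$ modulo $\Z$.

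Along a curve $\eta=\Omega_M+O(\epsilon)\omega$, where $M(u,w)=\det(w,\nabla_u\hat x)$. Moreover
\[
M(R\xi,\xi)=\kappa\tau\chi\det(\xi,\mathsf j\xi)+O(\delta)|\xi|^2,\qquad 0<\det(\xi,\mathsf j\xi)\le C|\xi|^2
\]
for $\xi\ne0$. These bounds are uniform near $s$, since $g$ dominates the Euclidean metric. By \eqref{eq:lines}, and the area bound on the annulus, $\int\eta$ lies in $[c\tau,C\tau a]$ up to an error $O(\delta)+o(1)$. Let $\epsilon\to0$ and then $\delta\to0$.
\end{proof}

\begin{lemma}\label{lem:walls}
Fix $E$.
\begin{enumerate}
\item If $(0,\gamma,a)\in W$ at $y$, then $\gamma\ne0$ and $\det(\gamma,y)\in\Z$.
\item If also $a\le E$ and $y$ is close enough to a singular point, then $y_1=\gamma_1=0$.
\item Let $\alpha$ be a class whose momentum at $x\in\partial B$ points into the interior of $B$, and let $p$ be a generator. For $b$ near $x$, the class $\alpha$ does not lie in $W$ at $b$, and its coefficient in $\rho_b(p)$ is $0\in\Bbbk$.
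\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Proposition~\ref{prop:left} and Lemma~\ref{lem:finite}.

Suppose a test function has $\Hess\psi\ge-C_\psi g$. By \eqref{eq:lines}, along curves
\begin{equation}\label{eq:semiconvex}
\omega_\psi\ge-(C_\psi+O(\tau+\epsilon))\,\omega .
\end{equation}
Hence classes in $W$ satisfy $\dd\psi_y(\gamma)\ge-C_\psi a$.

For (2), fix a cutoff $\kappa$ equal to $1$ near $s$. Taking $\psi=\pm\kappa x_1$ gives $|\gamma_1|\le CE$. Suppose $y_1\ne0$, and use affine coordinates on the complement of the upper half-line. Choose a real $k$ with $ky_1>y_2-\sigma$ and $1\le|k|\le C|y-s|/|y_1|$. Let
\[
\psi=\kappa\cdot\phi(kx_1-x_2+\sigma),
\]
where $\phi$ is convex, vanishes near $(-\infty,0]$, has slope at most $1$, and has slope $1$ at $ky_1-y_2+\sigma$. This function vanishes near $s$ and near the cut, and $C_\psi\le C|k|$. So $k\gamma_1-\gamma_2\ge-C|k|E$. Together with the same argument for the lower half-line, this gives
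\[
|\gamma_2y_1|\le CE|y-s| .
\]
This bound is trivial if $y_1=0$. It follows that the integer $\det(\gamma,y)$ equals $\gamma_1\sigma+O(E|y-s|)$. Since $\gamma_1$ is a bounded integer and $\sigma$ is irrational, $\gamma_1=0$ for $y$ near $s$. Then $\gamma_2y_1$ is a small integer, so $y_1=0$.

For (3), let $\psi$ be a regularized maximum of the $h_j$ and a small negative constant. It is convex, with $\psi(p)\le\psi(x)$ and $\dd\psi_x(v)<0$. A cap or triangle of class $\alpha$ near $x$ would have $\int\omega_\psi$ negative and bounded away from zero. This contradicts \eqref{eq:semiconvex} with $C_\psi=0$.
\end{proof}

By Lemmas~\ref{lem:finite} and~\ref{lem:walls}, there are increasing finite graphs $\Gamma_E\subset B$, $E=1,2,\dots$, with the following properties. The edges lie on rational lines. Near a singular point, $\Gamma_E$ is the invariant line. If $(0,\gamma,a)\in W$ at $y$ and $a\le E$, then $\Gamma_E$ contains a neighborhood of $y$ in the line through $y$ with direction $\gamma$. We include $\Delta$ and $\Gamma_E\cap\partial B$ among the vertices.

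\subsection{Cutting a triangle}

For a subset $Y$ of a chart, let $Q^\tau_Y$ be the set of nonempty sums of classes that lie in $W^\tau$ at points of $Y$. The next proposition is stated over $\Bbbk_0$.

\begin{proposition}\label{prop:local}
Fix $E$ and an interior point $x$ of $B$.
\begin{enumerate}
\item If $x\in B_0$, there is a $\delta>0$ such that $\rho_b(q)\equiv z^{[q]}$ below energy $\delta$ for all $q$ and $b$ near $x$.
\item Let $x\in B_0$ and fix $\tau$. If $q$ and $b$ are near $x$ and $q$ has large degree, then every class of energy at most $E$ in $\rho_b(q)$ is $[q]$ or lies in $[q]+Q^\tau_x$.
\item Let $x\in\Delta$. If $q$ and $b$ are near $x$, $q$ has large degree $N$, and $\tau$ is small, then every class of energy at most $E$ in $\rho_b(q)$ has $v_1=N(b_1-q_1)$. The three thresholds depend only on $E$.
\item For $p,r\in B(\frac1n\Z)$ and small $\tau$, we have $\langle\rho_r(p)\rangle_r\equiv\delta_{pr}$ modulo $T^E$.
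\end{enumerate}
\end{proposition}

\begin{proof}
(1) Deform the almost complex structures over a convex disk $D$ around $x$ to $J_{0,\epsilon}$, keeping \eqref{eq:compare}. By Lemma~\ref{lem:monotone}, triangles of area less than some $\delta$ stay over the interior of $D$ throughout the deformation. They lift to $D\times\R^2$, where the Lagrangians are planes meeting pairwise in at most one point. There are no bubbles or nonconstant strips there. So the count is that of the linear model in Section~\ref{sec:floer}.

For the other parts, take a sequence of triangles with $\epsilon\to0$, with fixed input, fixed $b$, and fixed class $\alpha$ of energy at most $E$. Choose a small annulus around $x$ that encloses $b$ and avoids the input. Over it the $g_\epsilon$-area is $O(1/\epsilon)$, while the radial function has $g_\epsilon$-gradient $O(\epsilon)$. By the coarea formula, some regular level of the radial function cuts the domain along a one-manifold of bounded $g_\epsilon$-length.

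Let $\Sigma_0$ be the piece containing the side on $F_b$. It lies over the disk bounded by that level. The rest of the domain is a union of disks, each attached along one component of the cut. At most one of them contains the input corner. If there is one, we call the arc along which it is attached the \emph{crosscut}.

By Lemma~\ref{lem:monotone}, boundedly many of the other disks meet a nodal fiber. Along a subsequence they give essential caps, of classes $\beta_1,\dots,\beta_k$. Each remaining disk lifts to the universal cover of $\pi^{-1}(B_0)$, where $\theta$ and $K$ are single-valued. By Stokes' theorem, its area and the integrals of $\dd\theta$ and $\lambda_K$ along its cut are $O(\epsilon)$ times the length of that cut. These disks together contribute nothing in the limit.

(2) Take a test function $\psi$ that equals $1$ near $x$ and vanishes on and outside the annulus. If there were a crosscut, $\omega_\psi$ would integrate to $\deg q$ over the disk containing the input. By \eqref{eq:compare} this is impossible once $\deg q>CE$. Thus $\Sigma_0$ contains the input. Stokes' theorem on $\Sigma_0$, for $\dd\theta$ and for $\lambda_K$, gives $\alpha=[q]+\sum\beta_i$. Since $W^\tau$ is closed and locally finite below energy $E$, each $\beta_i$ lies in $W^\tau$ at $x$ if the annulus was chosen small enough.

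(3) The crosscut is excluded in the same way. By Lemma~\ref{lem:walls}(2), for a small annulus and then small $\tau$, each $\beta_i$ has $\gamma_1=0$. Integrate the closed extension of $\dd\theta_1$ over $\partial\Sigma_0$.

(4) Take $x=b=r$ and $v=0$. Since $\det(\gamma,r)\in\frac1n\Z$ for integral $\gamma$, Proposition~\ref{prop:left} shows that no class of $W^\tau$ of energy at most $E$ lies at or near $r$ when $C\tau E<1/n$. For a small annulus there are therefore no essential caps.

Suppose there is a crosscut, converging to $y\ne r$. By Stokes' theorem, the area of $\Sigma_0$ tends to $a(r)-a(y)$, where $a$ is the energy of $\alpha$. This is negative, because the move from $y$ to $r$ is backward. So there is no crosscut. Hence $p=r$ and $\alpha=[r]$, and (1) gives the coefficient.
\end{proof}

\section{Wall-crossing from associativity}\label{sec:wall-crossing}

\subsection{Comparing nearby fibers}

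In this subsection $\tau$ is fixed. Let $V$ be a small convex disk in the interior of $B_0$. Because $|v|\le C(a+n)$, we can choose $V$, independently of $\tau$, so that two things hold. The energy of each class in $Q^\tau_V$ varies by at most a factor of two on $V$. And each $\rho_b(p)$ with $b\in V$ defines an element of $\cO_x$ for every $x\in V$.

For a subsemigroup $Q\subset Q^\tau_V$, let $G(Q)$ be the group of continuous automorphisms of the category $\cO_x$ that fix the objects and the scalars $T^a$ and have the form
\[
z^\alpha\mapsto z^\alpha\Bigl(1+\sum_{\beta\in Q}c_{\alpha,\beta}z^\beta\Bigr).
\]
The coefficients may depend on the source and target of $z^\alpha$. The group does not depend on $x\in V$.

\begin{lemma}\label{lem:generate}
Let $\mathcal C\subset\cO_x$ be a closed subcategory that is linear over the coefficients and all $T^a$, $a\in\R$. Suppose it contains all $\rho_x(p)$, and the inverse of each of its elements of the form $z^\alpha(1+\text{terms of positive energy})$. Then $\mathcal C=\cO_x$.
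\end{lemma}

\begin{proof}
Up to a power of $T$, a monomial $z^\alpha:d\to d'$ is $z^{[q]}/z^{[q']}$, for generators $q:d\to M$ and $q':d'\to M$ within $O(1/M)$ of $x$. The energies of $[q]$ and $[q']$ at $x$ tend to zero as $M\to\infty$. By Proposition~\ref{prop:local}(1), $\mathcal C$ contains an element $z^\alpha(1+O(T^{\delta/2}))$. Conclude by successive approximation.
\end{proof}

\begin{proposition}\label{prop:wall-crossing}
For $b,b'\in V$ there is a unique $\Theta_{b'b}\in G(Q^\tau_V)$ with $\rho_{b'}=\Theta_{b'b}\circ\rho_b$. It belongs to $G(Q^\tau_{[b,b']})$, and $\Theta_{b''b'}\Theta_{b'b}=\Theta_{b''b}$.
\end{proposition}

\begin{proof}
Uniqueness follows from Lemma~\ref{lem:generate}, and it implies the last formula. For existence we first prove a local statement.

\smallskip
\emph{Claim. Given $x\in V$, a bound $E$ and finitely many generators $p$, for all $b,b'$ close enough to $x$ there is a $\Theta\in G(Q^\tau_x)$ with $\rho_{b'}(p)\equiv\Theta\rho_b(p)$ below energy $E$ at $x$.}
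\smallskip

Let $\Bbbk_1$ be the ring of $\Bbbk_0$-valued functions of $(N,b,b')$, modulo those that vanish for all large $N$ and all $b,b'$ in some neighborhood of $x$ depending on $N$. We work in $\cO_x$ over $\Bbbk_1$. Lemma~\ref{lem:generate} holds over this ring with $\rho_b$ in place of $\rho_x$, by the same proof.

Choose $q_N\in B(\frac1N\Z)$ within $O(1/N)$ of $x$. Let $\alpha$ be a class of degree $-d$. For large $N$ we have $z^{\alpha+[q_N]}=T^tz^{[q]}$ for a unique generator $q:d\to N$ near $x$. Here $|q-x|=O(1/N)$, and $t$ tends to the energy of $\alpha$. Write $y_\alpha=T^tq$. By Proposition~\ref{prop:local}(1),(2),
\[
\Phi(z^\alpha):=z^{-[q_N]}\rho_b(y_\alpha)\in z^\alpha\Bigl(1+\sum_{\beta\in Q_x^\tau}\Bbbk_1z^\beta\Bigr).
\]
Thus $\Phi$ extends to an invertible linear operator on each $\cO_x(d,0)$. Define $\Phi'$ in the same way using $b'$.

Let $p:d'\to d$ be a generator. If $r$ occurs in $\mu^2(q,p)$ with bounded area, Lemma~\ref{lem:stokes} gives $\psi(r)-\psi(q)=O(1/N)$ for every test function. Using first a cutoff and then coordinates, we get $|r-x|=O(1/N)$. Hence, below any fixed energy,
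\[
\mu^2(y_\alpha,p)=\sum c_{\alpha'}y_{\alpha'},
\]
where the momenta of the $\alpha'$ are bounded independently of $N$. By \eqref{eq:functor},
\[
\sum c_{\alpha'}z^{\alpha'}=\Phi^{-1}\bigl(\rho_b(p)\Phi(z^\alpha)\bigr).
\]
The left side does not involve $b$. So the operator $\Psi=\Phi'\Phi^{-1}$ satisfies
\[
\Psi\rho_b(p)\Psi^{-1}=\rho_{b'}(p),
\]
where series act by multiplication.

Consider the morphisms $f$ for which $\Psi f\Psi^{-1}$ is again a multiplication operator. They form a subcategory as in Lemma~\ref{lem:generate}, so every morphism has this property. Conjugation by $\Psi$ is therefore an automorphism $\Theta$ of $\cO_x$. The form of $\Phi$ and $\Phi'$ shows that $\Theta\in G(Q^\tau_x)$.

Such an automorphism is freely specified by its values on two monomials $0\to0$ and on one monomial $d\to d+1$ for each $d$. Choose representatives of these values and evaluate them at $(N,b,b')$. The claim concerns finitely many coefficients, so it holds for one large $N$ and all $b,b'$ near $x$.

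\smallskip
Now let $b,b'\in V$ be arbitrary. For a given $p$, all series in question are supported in one set of classes, of which only finitely many have energy below a given bound anywhere on $V$. So convergence does not depend on the point of $V$ at which energy is measured. Subdivide $[b,b']$ and apply the claim with larger and larger $E$ and sets of generators. This gives $\Theta^{(i)}\in G(Q^\tau_{[b,b']})$ with $\Theta^{(i)}\rho_b(p)\to\rho_{b'}(p)$ for every $p$. The $\Theta^{(i)}$ preserve leading terms, so the $f$ for which $\Theta^{(i)}f$ converges satisfy the hypotheses of Lemma~\ref{lem:generate}. Hence $\Theta^{(i)}$ converges, and its limit is $\Theta_{b'b}$.
\end{proof}

\subsection{Straightening the walls}\label{sec:straight}

From now on the coefficients lie in $\Bbbk$. Suppose a class $\beta$ with momentum $\gamma$ lies in $W^\tau$ at points $y_\tau\in[b,b']$, for a sequence $\tau\to0$ with $y_\tau\to y$. By Proposition~\ref{prop:left}, $\det(\gamma,y_\tau)$ tends to the integer $\det(\gamma,y)$ strictly from above. Since finitely many classes matter below each energy, we obtain the following rule.

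\begin{quote}
The automorphism $\Theta_{b'b}$ involves only sums of classes that lie in $W$ at points $y\in[b,b']$, and for which part of $[b,b']$ is strictly to the left of the oriented line $y+\R\gamma$.
\end{quote}

The rule and the composition law have four consequences. Each concerns coefficients of classes of energy less than $E$.

\begin{enumerate}
\item[(W1)] The coefficients of $\rho_b(p)$ are locally constant for $b\notin\Gamma_E$.
\item[(W2)] For a nonzero $w\in T_xB$, the automorphism $\Theta_{x+tw,x}$ is independent of small $t>0$. The limit $\Theta^w_x$ involves only momenta with $\det(\gamma,w)>0$.
\item[(W3)] Let $y$ be interior to an edge with primitive tangent $\gamma$. Then $S_{y,\gamma}:=\Theta^w_y$ is the same for all $w$ with $\det(\gamma,w)>0$. It involves only momenta in $\Z_{>0}\gamma$, and its coefficients are locally constant along the edge. Crossing the edge from right to left transforms $\rho_b$ by $S_{y,\gamma}S_{y,-\gamma}^{-1}$.
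\item[(W4)] The product of the crossings around a regular interior vertex is the identity.
\end{enumerate}

For (W3), note that the rule makes $\Theta_{b'b}$ trivial both for a short segment off the edge and for a short segment along it.

\section{The tropical product}\label{sec:tropical}

\subsection{Scattering diagrams and jagged paths}\label{sec:tropical-defs}

A \emph{scattering diagram} assigns a real series $f_{y,\gamma}=1+\sum c_\beta z^\beta$ to each $y\in B_0$ outside a countable set and each primitive $\gamma\in\Lambda_y$. The classes $\beta$ have degree zero and momentum in $\Z_{>0}\gamma$. Below each energy $E$ we require the following. The nontrivial $f_{y,\gamma}$ are carried by the oriented edges of a finite graph of the shape of $\Gamma_E$. Their coefficients are locally constant along the edges. Finitely many classes occur on each edge, and their energies are positive on its closure in $B_0$.

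Crossing an edge with tangent $\gamma$ from right to left acts by
\begin{equation}\label{eq:crossing}
z^\alpha\mapsto z^\alpha(f_{y,\gamma}f_{y,-\gamma})^{\det(\gamma,v(\alpha))}.
\end{equation}
At a vertex, each oriented edge is incoming or outgoing. Near $s\in\Delta$, let $\zeta$ be the monomial of the class $(0,(0,1),\partial_2K)$, and use subscripts $\pm$ for the directions $\pm(0,1)$. The \emph{scattering diagram of $B$} is defined by three conditions.
\begin{enumerate}
\item[(K1)] The product of the crossings around a regular interior vertex is the identity.
\item[(K2)] At a singular point, $f^{\rm out}_\pm=(1+\zeta^{\pm1})f^{\rm in}_\pm$.
\item[(K3)] Edges outgoing from $\partial B$ carry the function $1$.
\end{enumerate}

A \emph{jagged path} from $p\in B(\frac1n\Z)$ to $b$ is a piecewise straight path in $B_0$. Each piece carries a term $cz^\alpha$ of degree $n$ and runs in the direction $v(\alpha)$. The first term is $z^{[p]}$. At a bend the path crosses an edge transversely, and $cz^\alpha$ is replaced by a term of higher energy in $cz^\alpha(f_{y,\gamma}f_{y,-\gamma})^{|\det(\gamma,v(\alpha))|}$.

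We call $b$ \emph{general} if no path of this kind, followed backward from $b$ with any class, meets a vertex or runs along an edge before its momentum vanishes. We also require that $b$ lie on no edge. This excludes a countable union of segments. For general $b$, let $\vartheta^b_p$ be the sum of the last terms of all jagged paths from $p$ to $b$. The product on $\bigoplus A_n$ is
\begin{equation}\label{eq:product}
\vartheta_q\vartheta_p=\sum_r\Bigl(\lim_{b\to r}\langle\vartheta^b_q\vartheta^b_p\rangle_r\Bigr)\vartheta_r .
\end{equation}

\begin{remark}
These are the constructions of \cite{ks06,gs11,gs-theta,ghs}, filtered by energy. If $K$ comes from an integral polarization $\varphi$, one passes to the conventions of \cite{ghs} by taking $T$ as the degeneration parameter and rescaling $\vartheta_p$ by $T^{n(\varphi-K)(p)}$. We use no results about these rings. The arguments below show that the diagram exists and is unique, and that the sums and the limit in \eqref{eq:product} make sense.
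\end{remark}

\subsection{Passing a singular point}

Near $s$, the classes occurring in (W3) correspond to monomials $T^e\zeta^k$, and $e$ is their energy at $s$. By Lemma~\ref{lem:finite}, finitely many values $e<E$ occur. A nonzero term can be moved backward along its edge, and its energy stays positive. So outgoing terms have $e\ge0$. Incoming terms have $e\ge c|k|>0$, and finitely many of them have $e<E$.

The two crossings from left to right, above and below $s$, are therefore well defined:
\[
\Theta_\uparrow=S^{\rm in}_-(S^{\rm out}_+)^{-1},\qquad
\Theta_\downarrow=S^{\rm out}_-(S^{\rm in}_+)^{-1}.
\]
They are series in $T$ whose coefficients are Laurent series in $\zeta$ and in $\zeta^{-1}$ respectively.

\begin{lemma}\label{lem:singular}
Let $q:d\to d+N$ be a generator with $q_1=-1/N$ and $|q_2-\sigma|<1/N$. For large $N$, the series $\Theta_\uparrow(z^{[q]})$ and $\Theta_\downarrow(z^{[q]})$, transported to the right side of $s$, agree in all terms with $e<E$.
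\end{lemma}

\begin{proof}
Let $b$ be near $s$ on the left, and let $\alpha$ occur in $\rho_b(q)$ with energy less than $E$. By Proposition~\ref{prop:local}(3), $\alpha$ moves backward toward a point $r$ with $r_1=-1/N$, so it stays on the left. By (W1) its coefficient does not change. Its energy therefore stays nonnegative, and it travels a distance $O(N^{-1/2})$. For large $N$ it reaches $r$ without meeting $\Gamma_E$. Proposition~\ref{prop:local}(4) gives $\alpha=[q]$, and shows in the same way that $[q]$ has coefficient one. Thus $\rho_b(q)\equiv z^{[q]}$ below energy $E$ on the left.

By (W3), each of the two series now computes $\rho_b(q)$ for suitable $b$ on the right. By (W1), the coefficient of any fixed class with $e<E$ is constant on the right side near $s$.
\end{proof}

\subsection{Identifying the walls}

\begin{proposition}\label{prop:diagram}
There is a unique scattering diagram satisfying \textup{(K1)--(K3)}, and
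\[
S_{y,\gamma}(z^\alpha)=z^\alpha f_{y,\gamma}^{\det(\gamma,v(\alpha))}.
\]
\end{proposition}

\begin{proof}
Give $\cO_x$ the Poisson bracket $\{z^\beta,z^\alpha\}=\det(v(\beta),v(\alpha))z^{\alpha+\beta}$. The derivation $\log S_{y,\gamma}$ is a sum of terms indexed by classes $\beta$. Call such a term \emph{standard} if it equals $c\{z^\beta,\cdot\}$ with $c\in\R$. The standard derivations form a Lie algebra $\mathfrak g$. It is the sum of its parts with momenta on the various rays, because $\{z^\beta,\cdot\}=0$ when $v(\beta)=0$.

Work below energy $E$. We claim the following at each interior vertex, for each $e<E$. If the incoming terms of energy at most $e$ there are standard, then so are the outgoing ones, and they are given by (K1) or (K2).

At a regular vertex this is the argument of \cite{ks06}. Given the incoming automorphisms, (W4) determines the outgoing ones by induction on energy. At each step, the error in the product is split according to the rays of its momenta and cancelled by outgoing terms. If the incoming terms are standard, this induction stays inside $\mathfrak g$.

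At a singular point, let $\bar S^{\rm out}_\pm$ be the automorphisms prescribed by (K2), through order $T^e$. Let $\bar\Theta_\uparrow$ and $\bar\Theta_\downarrow$ be the resulting crossings. Take $q$ as in Lemma~\ref{lem:singular}. The energy $NK(q)$ of $[q]$ at $s$ tends to zero with $1/N$, so the lemma applies through relative order $T^e$.

On the invariant line, $[q]$ has $v_1=1$. So if $u$ denotes $z^{[q]}$ continued above $s$, its continuation below $s$ is $\zeta u$. Therefore
\[
\bar\Theta_\uparrow(z^{[q]})=u(1+\zeta)f^{\rm in}_+f^{\rm in}_-
=\zeta u(1+\zeta^{-1})f^{\rm in}_+f^{\rm in}_-=\bar\Theta_\downarrow(z^{[q]}).
\]
Suppose $e'\in[0,e]$ is the least order in $T$ at which $S^{\rm out}_\pm\ne\bar S^{\rm out}_\pm$ for one of the signs. The incoming automorphisms are the identity at order $T^0$. Hence the coefficient of $T^{e'}$ in $(\Theta_\uparrow-\bar\Theta_\uparrow)(z^{[q]})$ comes only from the outgoing factor, and it lies in $u\zeta\,\Bbbk[[\zeta]]$. Likewise that of $(\Theta_\downarrow-\bar\Theta_\downarrow)(z^{[q]})$ lies in $u\,\Bbbk[[\zeta^{-1}]]$. By Lemma~\ref{lem:singular} these coefficients are equal, so both vanish.

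The monomials $z^{[q]}$, their inverses and the powers of $T$ generate all monomials. Indeed, they connect all objects. The two choices of $q$ with given source and target differ by $\zeta$, up to a power of $T$. And comparing a composite of two of them with a single one gives a class of degree zero with $v_1=1$. So $S^{\rm out}_\pm=\bar S^{\rm out}_\pm$ at order $T^{e'}$. This contradiction proves the claim.

Now suppose some term is not standard. Move it backward to the initial vertex of its edge, and call its energy there its initial energy. By Lemma~\ref{lem:walls}(3) this vertex is not on $\partial B$; that lemma also gives (K3). There are finitely many initial energies below $E$, so we may choose a nonstandard term whose initial energy $e$ is least. An incoming term of energy at most $e$ at its vertex has initial energy less than $e$, and so is standard. This contradicts the claim.

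Thus every term is standard. Exponentiating defines the $f_{y,\gamma}$, and the claim gives (K1) and (K2). Uniqueness follows by the same choice of least initial energy, applied to a term in which two diagrams differ.
\end{proof}

\subsection{Identifying the triangles}

\begin{lemma}\label{lem:constant}
Let $r\in B(\frac1n\Z)$ and let $w\in T_rB$ have irrational slope. Then $\langle\Theta^w_rf\rangle_r=\langle f\rangle_r$ for every series $f$ of degree $n$. In particular, $\lim_{b\to r}\langle\rho_b(p)\rangle_r=\delta_{pr}$ for $p\in B(\frac1n\Z)$, the limit being over general $b$.
\end{lemma}

\begin{proof}
Work below energy $E$. The automorphism $\Theta^w_r(\Theta^{-w}_r)^{-1}$ is a product of crossings, so it lies in $\exp\mathfrak g$. Split $\mathfrak g=\mathfrak g_+\oplus\mathfrak g_-$ according to the sign of $\det(v(\beta),w)$. By induction on energy, this automorphism factors as $\Theta_+\Theta_-^{-1}$ with $\Theta_\pm\in\exp\mathfrak g_\pm$. Then
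\[
\Theta_+^{-1}\Theta^w_r=\Theta_-^{-1}\Theta^{-w}_r .
\]
By (W2) the two sides involve momenta in disjoint open half-planes, so both are the identity. Hence $\Theta^w_r\in\exp\mathfrak g$.

A bracket $\{z^\beta,z^\alpha\}$ vanishes when $v(\alpha)+v(\beta)=0$. So $\exp\mathfrak g$ preserves $\langle\cdot\rangle_r$. The last assertion follows from Proposition~\ref{prop:local}(4) and (W1), since each of the finitely many sectors of $\Gamma_E$ at $r$ contains an irrational direction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fiber}]
We must show that $\rho_b(p)=\vartheta^b_p$ over $\Bbbk$. Take a class $\alpha$ of energy less than $E$ at $b$, and move it backward. By (W1), its coefficient in $\rho(p)$ is constant until it reaches an edge. There Proposition~\ref{prop:diagram} and \eqref{eq:crossing} express the coefficient as a finite linear combination of coefficients on the other side. The weights are exactly those in the definition of a jagged path. Continue backward with each class that appears.

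We stop a branch in three cases. If its energy becomes negative, its coefficient is zero. If it reaches $\partial B$, its coefficient is zero by Lemma~\ref{lem:walls}(3). If its momentum vanishes at a point $r$, then by Lemma~\ref{lem:constant} its coefficient is one when $r=p$ and the class is $[p]$, and is zero otherwise. The surviving branches are exactly the jagged paths from $p$ with final class $\alpha$.

It remains to check that the process ends. Choose disks $U'\Subset U$ around each singular point, such that $\Gamma_E\cap U$ is the invariant line. A bend outside the disks $U'$ costs a definite amount of energy, so a branch has finitely many of these. Inside $U$ a bend does not change $v_1$, so $x_1$ is monotone and the branch bends at most once per visit. Between two bends in the disks $U'$ it therefore travels a definite distance in a straight line, which also costs a definite amount of energy. So each branch has finitely many straight pieces, each of finite length, and it meets $\Gamma_E$ finitely often. By K\"onig's lemma the whole tree is finite.
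\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\mu^2(q,p)=\sum_rc_r\,r$ over $\Bbbk$. By Lemma~\ref{lem:constant}, equation \eqref{eq:functor} and Theorem~\ref{thm:fiber},
\[
c_r=\lim_{b\to r}\langle\rho_b(\mu^2(q,p))\rangle_r=\lim_{b\to r}\langle\vartheta^b_q\vartheta^b_p\rangle_r .
\]
This is \eqref{eq:product}. Modulo $T^E$ only finitely many coefficients are involved, by Lemma~\ref{lem:finite}, so equality in $\Bbbk$ gives the stated congruence.

If $K$ is single-valued, Lemma~\ref{lem:stokes} shows that every triangle with corners $p,q,r$ has area $nK(p)+mK(q)-(n+m)K(r)$. Then no other exponent occurs on either side, and it suffices to take $E$ larger than these finitely many numbers.
\end{proof}

\section{Plane cubics and K3 surfaces}

\subsection{The projective plane}

Start with the standard triangle, and trade one, two or three of its corners for focus-focus singularities. The results are the affine manifolds of $\C\mathbb P^2$ with a conic and a line, with a nodal cubic, and with a smooth cubic. The singular points lie on the segments from the barycenter to the vertices. Cutting along these segments and assigning them equal kinks gives the data of Proposition~\ref{prop:potential}. So Theorem~\ref{thm:main} applies in all three cases.

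In the first case the only wall functions are $1+\zeta^{\pm1}$. Suppose $p$ and $q$ lie on opposite sides of the invariant line, at $x_1=a/n$ and $x_1=a'/m$. One of the two jagged paths crosses the line, with exponent $k=\min(|a|,|a'|)$. The structure constants are then the binomial coefficients $\binom ki$ found in \cite{pascaleff}. In the other two cases the invariant lines cross at the barycenter, with determinant three, and the structure constants include the contributions of the scattered walls.

\subsection{Arbitrary almost complex structures}

\begin{proof}[Proof of Theorem~\ref{thm:k3}]
Any two regular choices give isomorphic Floer products, by the argument of \cite[\S8c]{seidel-quartic}. We recall it in order to record an energy bound. The morphisms between the two copies of the sphere $L(d)$ are computed with a small Morse function having two critical points. The generators of index zero, one in each direction, are cocycles. The triangles of low energy compute the Morse product, so their composite is the unit times a scalar of valuation close to zero. Composition with these generators gives the isomorphisms, and it lowers valuations by at most a multiple of the size of the perturbation. We may thus assume that the matrices of the isomorphisms and of their inverses have entries of valuation at least $-1$.

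Restrict to the sections with $|d|\le M$. Let $I_M$ be the affine variety of systems of linear maps $HF^0(L(d),L(d+n))\to A_n$, together with their inverses, that intertwine the products. By Theorem~\ref{thm:main} and the previous paragraph, its defining equations can be solved up to errors of arbitrarily large valuation by points whose coordinates have valuation at least $-1$. So $1$ is not in the ideal that they generate. The complex Novikov field is algebraically closed, and hence $I_M$ is nonempty.

Each $I_M$ is a torsor under an algebraic group, and the restriction maps $I_{M'}\to I_M$ are equivariant. Their images are cosets of closed subgroups, so they stabilize as $M'\to\infty$. The stable images form a surjective inverse system of nonempty sets. A point of its limit is the required system of isomorphisms.
\end{proof}

\end{document}
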